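\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Wq}{W^{-1,n}_{\overline\Omega}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Global identifiability at critical regularity]{Global identifiability of first order perturbations of the Laplacian and of fluid parameters at critical regularity}
\author{Claude}
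\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inverse boundary problem for $-\Delta-2iA\cdot\nabla+q$ on a bounded Lipschitz domain in $\R^n$, $n\ge3$. We prove that the Cauchy data determine complex coefficients $A\in L^n$ and $q\in L^{n/2}$, or more generally $q\in W^{-1,n}$, up to a gauge transformation. These are the scale invariant classes, and no smallness is assumed. Uniqueness follows for the magnetic Schr\"odinger operator and for the advection diffusion equation with vector fields in $L^n$. In the acoustic tomography of a moving fluid, we recover a measurable sound speed and a velocity of class $L^n$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded open set with Lipschitz boundary, occupied by a fluid with sound speed $c$, density $\rho$, velocity $v$ and absorption $\alpha$. In the model of acoustic tomography studied in \cite{Ag}, \cite{AN}, \cite{Liu}, the amplitude $u$ of a pressure wave of frequency $\omega>0$ obeys
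\begin{equation}\label{eq_L}
L_{A,q}u:=(-\Delta-2iA\cdot\nabla+q)u=0\quad\text{in }\Omega,
\end{equation}
where
\begin{equation}\label{eq_fluid}
A=\frac{\omega v}{c^2}+\frac i2\nabla\log\rho,\qquad q=-\frac{\omega^2}{c^2}-2i\omega\frac{\alpha}{c},\qquad \alpha=\omega^{z(x)}\alpha_0(x).
\end{equation}
One wants to find the fluid parameters by observing such waves on $\p\Omega$.

We first consider general coefficients, which are always extended by zero to $\R^n$. Let $A\in L^n(\Omega;\C^n)$. Let $q$ belong to the space $\Wq$ of distributions on $\R^n$ of the form
\[
q=q^0+\nabla\cdot F^0,\qquad q^0\in L^{n/2}(\Omega;\C),\quad F^0\in L^n(\Omega;\C^n).
\]
By Sobolev's inequality, the form
\begin{equation}\label{eq_form}
\mathcal B(u,w)=\int_\Omega\big[\nabla u\cdot\nabla w-2i(A\cdot\nabla u)w+q^0uw-F^0\cdot\nabla(uw)\big]dx
\end{equation}
is bounded on $H^1(\Omega)\times H^1(\Omega)$, and it depends only on $A$ and $q$. If $u\in H^1(\Omega)$ solves \eqref{eq_L}, we define $\mathcal Nu\in H^{-1/2}(\p\Omega)$ by $\langle\mathcal Nu,w|_{\p\Omega}\rangle=\mathcal B(u,w)$. The set of the Cauchy data is
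\[
C_{A,q}=\{(u|_{\p\Omega},\mathcal Nu):u\in H^1(\Omega),\ L_{A,q}u=0\text{ in }\Omega\}.
\]
When $F^0=0$, $\mathcal Nu$ is the weak normal derivative. When the Dirichlet problem is well posed, $C_{A,q}$ is the graph of the Dirichlet--to--Neumann map.

Conjugating $L_{A,q}$ by $e^{i\varphi}$, with $\varphi\in C_0^\infty(\Omega)$, changes the coefficients but not the Cauchy data. B.~Liu \cite{Liu} proved that, on a smooth domain, the Dirichlet--to--Neumann map determines $A\in H^1\cap L^\infty$ and $q\in L^\infty$ up to a gauge transformation. Our main result removes both the derivative and the boundedness.

\begin{thm}\label{thm_main}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded open set with Lipschitz boundary. Let $A_1,A_2\in L^n(\Omega;\C^n)$, and let $q_1,q_2\in L^{n/2}(\Omega;\C)$ or, more generally, $q_1,q_2\in\Wq$. If $C_{A_1,q_1}=C_{A_2,q_2}$, then there is a compactly supported $\varphi\in W^{1,n}(\R^n;\C)$ such that
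\begin{equation}\label{eq_gauge}
A_1=A_2+\nabla\varphi,\qquad q_1=q_2+2A_2\cdot\nabla\varphi+(\nabla\varphi)^2-i\Delta\varphi\quad\text{in }\R^n.
\end{equation}
\end{thm}

In particular, $\varphi$ vanishes outside $\Omega$ if $\R^n\setminus\overline\Omega$ is connected. In the next two corollaries the gauge is trivial.

\begin{cor}\label{cor_real}
If the coefficients in Theorem \ref{thm_main} are real, then $A_1=A_2$ and $q_1=q_2$.
\end{cor}

\begin{cor}\label{cor_adv}
Let $V_1,V_2\in L^n(\Omega;\R^n)$. If the operators $-\Delta+V_j\cdot\nabla$, $j=1,2$, have the same Cauchy data, then $V_1=V_2$.
\end{cor}

The magnetic Schr\"odinger operator $(D+A)^2+q$, $D=-i\nabla$, equals $L_{A,q'}$ with $q'=q-i\nabla\cdot A+A^2\in\Wq$. In this case $\mathcal Nu$ is the usual magnetic normal derivative $\p_\nu u+i(A\cdot\nu)u$.

\begin{cor}\label{cor_mag}
Let $A_j\in L^n(\Omega;\C^n)$ and $q_j\in\Wq$. If the operators $(D+A_j)^2+q_j$, $j=1,2$, have the same Cauchy data, then $\curl A_1=\curl A_2$ and $q_1=q_2$.
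\end{cor}

\textbf{Remark.} The norms of $A\in L^n$ and $q\in L^{n/2}$ are invariant under the scaling of \eqref{eq_L}. For smaller exponents the form \eqref{eq_form} is in general unbounded. Moreover, Theorem \ref{thm_main} is false for $A\in L^p$, $q\in L^{p/2}$ whenever $2\le p<n$, although in the following example it fails only because solutions cease to exist.

Let $\Omega$ be the unit ball, $A=0$ and $q=-\gamma|x|^{-2-\eps}$, where $\gamma>0$ and $\eps>0$ is so small that $q\in L^{p/2}$. Suppose that $u\in H^1(\Omega)$ solves \eqref{eq_L} away from the origin. Each spherical harmonic coefficient of $u$ has the form $r^{1-n/2}y(s)$, where $s=2\gamma^{1/2}\eps^{-1}r^{-\eps/2}$ and $y$ solves Bessel's equation. Hardy's inequality gives $\int^\infty s|y'(s)|^2ds<\infty$, and the Bessel asymptotics force $y=0$. Thus $C_{0,q}=\{(0,0)\}$ for every $\gamma>0$.

\medskip
For the fluid, we assume that the parameters are real and measurable, and that
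\begin{equation}\label{eq_hyp}
\begin{gathered}
c_j\ge c_0>0,\qquad v_j\in L^n(\Omega;\R^n),\qquad \rho_j>0,\quad\log\rho_j\in W^{1,n}(\Omega),\\
\alpha_{0,j}\in L^{n/2}(\Omega),\qquad z_j\in L^\infty(\Omega),\quad z_j\ne0\ \text{a.e.}
\end{gathered}
\end{equation}

\begin{cor}\label{cor_fluid}
Consider two fluids satisfying \eqref{eq_hyp}. Suppose that the operators given by \eqref{eq_L}, \eqref{eq_fluid} have the same Cauchy data at $k$ distinct frequencies, and that one of the following holds:
\begin{itemize}
\item[(i)] $k=1$, $\alpha_1=\alpha_2=0$, and $\rho_1,\rho_2$ are constant;
\item[(ii)] $k=2$ and $\alpha_1=\alpha_2=0$;
\item[(iii)] $k=3$.
\end{itemize}
Then $c_1=c_2$, $v_1=v_2$, $\alpha_1=\alpha_2$, and $\rho_1/\rho_2$ is constant on each component of $\Omega$.
\end{cor}

These statements go back to \cite{Ag}, \cite{AN}. In \cite{Liu} they are proved for $c,v\in H^1\cap L^\infty$, $\rho\in H^2\cap W^{1,\infty}$ and bounded absorption. The assumptions \eqref{eq_hyp} allow $c$ and $v$ to jump across interfaces.

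Let us compare these results with earlier work. For the magnetic Schr\"odinger operator, uniqueness was first proved in \cite{Sun} under a smallness condition, which was removed for smooth coefficients in \cite{NSU}. The strongest results known to us are those of Krupchyk and Uhlmann \cite{KU14}, for $A,q\in L^\infty$, and of Haberman \cite{Hab18}, for $n=3$, $q\in W^{-1,3}$ and $A$ small in $W^{s,3}$, $s>0$. Haberman suggested that the smallness and the extra regularity could be removed, at least for $A\in L^p$, $p>3$. Corollary \ref{cor_mag} does this at the endpoint and in all dimensions. For the advection diffusion equation, uniqueness was known for $V\in C^{0,\gamma}$, $\gamma>2/3$, by \cite{Poh}, and for $V\in H^1\cap L^\infty$, by \cite{KU18}.

More is known for the Calder\'on problem, where the drift is a gradient. Following \cite{SU}, uniqueness was obtained for $C^1$ conductivities in \cite{HT}, for Lipschitz conductivities in \cite{CR}, and for $W^{1,n}$ conductivities in \cite{Hab15} when $n=3,4$. Chen, Jiang, Liu and Tao \cite{CJLT1} recently settled the $W^{1,n}$ case for all $n\ge4$. Their paper \cite{CJLT2} also treats uniformly elliptic conductivities in $H^1$ and in certain H\"older classes; see also \cite{MLiu}. Those last results use the divergence structure of the equation and are not contained in Theorem \ref{thm_main}.

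Our proof builds on the averaged trace norm method of \cite{CJLT1}. In that method one superposes complex exponentials with a common real part of size $\tau$, imposes $o(\tau^{n-2})$ linear conditions to correct them to exact solutions, and recovers the potential from a trace. We also use the averaging of \cite{HT}, the convexified weights of \cite{KSU}, \cite{ST}, \cite{KU14}, \cite{CR}, and the transport equation arguments of \cite{Sun}, \cite{ER}.

A general first order term brings three new difficulties. First, it does not become small as $\tau\to\infty$. We absorb it, modulo an operator of small rank, by a Schatten bound that is uniform in the convexification parameter. Second, the amplitudes need not be bounded, so we restrict them to the two-dimensional planes on which $A$ is not too large. Third, the potential appears one power of $\tau$ below the vector field, while the remainders come with no rate of decay. This is overcome by Proposition \ref{prop_key}, our main estimate.

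In Section \ref{sec_CGO} we construct families of solutions, and in Section \ref{sec_key} we prove the main estimate. Theorem \ref{thm_main} and Corollaries \ref{cor_real}--\ref{cor_mag} are proved in Section \ref{sec_proof}, and Corollary \ref{cor_fluid} in Section \ref{sec_fluid}. Appendix \ref{app} contains a solvability result for the Laplacian with a convexified weight.

\section{Construction of complex geometric optics solutions}\label{sec_CGO}

Let $B_r=\{|x|<r\}$. After a dilation, $\overline\Omega\subset B_1$. Fix $\chi_r\in C_0^\infty(B_{r+1};[0,1])$ equal to $1$ on $B_r$. We write $\|\cdot\|_r$ for the norm of $L^r(\R^n)$ and put $\cL=(L^2\cap L^n)(\R^n)\subset L^3(\R^n)$.

Every $q\in\Wq$ equals $\nabla\cdot F$ with $F=F^0+\nabla\Delta^{-1}q^0\in\cL$. This follows from the Hardy--Littlewood--Sobolev inequality and the decay $F=\mathcal O(|x|^{1-n})$. For $u\in H^1_{\rm loc}$, the product $qu=\nabla\cdot(Fu)-F\cdot\nabla u$ does not depend on the choice of $F$. Hence $L_{A,q}$ has the form
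\begin{equation}\label{eq_VW}
Lu=-\Delta u+V\cdot\nabla u+\nabla\cdot(Wu),\qquad V,W\in\cL,
\end{equation}
with $Z:=V+W=-2iA$. The adjoint $L^*$ has the same form, with $(V,W)$ replaced by $(-\overline W,-\overline V)$.

For $\tau\ge1$ and $\sigma\in\mathbb S^{n-1}$, set $\nabla_\tau=\nabla+\tau\sigma$ and
\[
L_\tau u=e^{-\tau\sigma\cdot x}L(e^{\tau\sigma\cdot x}u)=p(D)u+V\cdot\nabla_\tau u+\nabla_\tau\cdot(Wu).
\]
The symbol $p(\xi)=|\xi|^2-\tau^2-2i\tau\sigma\cdot\xi$ vanishes on $\Sigma=\{\xi\perp\sigma:|\xi|=\tau\}$. Put
\[
\delta(\xi)=\dist(\xi,\Sigma),\qquad \varrho=1+\delta,\qquad J(\xi)=(\tau^2+|\xi|^2)^{1/2},\qquad N=\tau^{n-2}.
\]
Then $|p|\asymp J\delta$ and $J\lesssim\tau\varrho$. Also $\varrho\asymp J$ where $\delta\ge\tau/16$. Here and below, implicit constants are independent of $\tau$ and $\sigma$.

We identify functions of $\xi$ with Fourier multipliers, and functions of $x$ with multiplication operators. Let $\Theta$ and $\Pi_\mu$ be the characteristic functions of $\{|\xi|\le2\tau\}$ and $\{\delta\le2\mu\}$. Let $X$ and $Y$ be the spaces $H^1(\R^n)$ and $H^{-1}(\R^n)$ with the norms
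\[
\|u\|_X=\|\varrho u\|_2,\qquad\|f\|_Y=\|J^{-1}f\|_2.
\]
The weights $\varrho,J\ge1$ are $1$-Lipschitz, so multiplication by a function in $C_0^\infty$ is bounded on $X$ and $Y$, uniformly in $\tau,\sigma$. Both norms are unchanged when $\sigma$ is replaced by $-\sigma$. By Sobolev's inequality and the density of bounded functions in $L^n$,
\begin{equation}\label{eq_sob}
\|fJ^{-1}\|\lesssim\|f\|_n,\qquad\lim_{\tau\to\infty}\|fJ^{-1}\|=0\qquad(f\in L^n),
\end{equation}
where $\|\cdot\|$ denotes the operator norm.

We use the normalized Schatten norms
\[
[T]_r=(N^{-1}\tr|T|^r)^{1/r},\qquad [T]_\infty=\|T\|,
\]
which satisfy H\"older's inequality. For any $s>0$, the singular value decomposition gives
\begin{equation}\label{eq_cheb}
T=T'+T'',\qquad\|T'\|\le s,\qquad\operatorname{rank}T''\le s^{-r}[T]_r^r\,N.
\end{equation}
The Kato--Seiler--Simon inequality \cite[Theorem 4.1]{Simon} states that
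\begin{equation}\label{eq_KSS}
\tr|f(x)g(D)|^r\le(2\pi)^{-n}\|f\|_r^r\|g\|_r^r,\qquad2\le r<\infty.
\end{equation}
Since $|\{\delta\le\mu\}|\lesssim\mu^2N$ for $\mu\lesssim\tau$, it follows that for $1\le\mu\le\tau$,
\begin{equation}\label{eq_S3}
[f\Pi_\mu]_3\lesssim\mu^{2/3}\|f\|_3,\qquad[f\,\Theta1_{\{\varrho\ge\mu\}}\varrho^{-1}]_3\lesssim\mu^{-1/3}\|f\|_3.
\end{equation}

For an operator $U$ from a Hilbert space to $X$, we regard $\varrho U$ as a map into $L^2$ and set
\[
\tn U=\|\varrho U\|+[\varrho U]_2.
\]
Then $[\varrho U]_r\le\tn U$ for $2\le r\le\infty$. By \eqref{eq_sob} and \eqref{eq_S3},
\begin{equation}\label{eq_fU}
[fU]_2\le[f\Theta\varrho^{-1}]_3[\varrho U]_6+\|f(1-\Theta)\varrho^{-1}\|\,[\varrho U]_2\lesssim\|f\|_\cL\tn U.
\end{equation}

We can now solve the conjugated equation outside a subspace of small dimension.

\begin{prop}\label{prop_solv}
Let $L$ be as in \eqref{eq_VW} and let $0<\eta<1$. There is a constant $C_\eta$ with the following property. For all large $\tau$ and all $\sigma$, there are an operator $\mathcal G:Y\to X$ of norm at most $C_\eta$ and a closed subspace $Y_0\subset Y$ of codimension at most $\eta N$, such that $L_\tau\mathcal Gf=f$ in $B_3$ for $f\in Y_0$.
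\end{prop}

\begin{proof}
Let $t=\sigma\cdot x$ and $\phi=\tau t+Mt^2/2$, with $M\ge1$ to be chosen. Implicit constants in this proof are independent of $M$. Lemma \ref{lem_free} provides an operator $G:Y\to X$ such that $Gf$ is supported in $B_4$, $-e^{-\phi}\Delta(e^\phi Gf)=f$ in $B_3$, and
\begin{equation}\label{eq_G}
M^{1/2}\|Gf\|_2+\|m\Theta Gf\|_2+M^{-1/2}\|Gf\|_X\lesssim\|f\|_Y,
\end{equation}
where $m(\xi)=M^{1/2}+|\sigma\cdot\xi|+M^{-1/2}\varrho(\xi)$. Therefore $e^{-\phi}L(e^\phi Gf)=f+Kf$ in $B_3$, where
\[
Kf=V\cdot\nabla_\tau Gf+\nabla_\tau\cdot(WGf)+Mt(\sigma\cdot Z)Gf.
\]
In the first two terms write $G=\Theta G+(1-\Theta)G$. Note that $\|J(1-\Theta)Gf\|_2\lesssim M^{1/2}\|f\|_Y$. By \eqref{eq_sob} and its adjoint, the contributions of $(1-\Theta)G$ and the third term tend to zero in the norm of operators on $Y$, as $\tau\to\infty$ with $M$ fixed.

By \eqref{eq_G}, the rest of $K$ is a sum of $2n$ operators
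\[
T_1\,g\,\Theta m^{-1}\,T_2,\qquad \|T_1\|_{L^2\to Y}\|T_2\|_{Y\to L^2}\lesssim1,
\]
where $g$ is a component of $V$ or $W$. Given $\eps>0$, let $g^\flat=g1_{\{|g|>\eps M^{1/2}\}}$. Then $\|(g-g^\flat)\Theta m^{-1}\|\le\eps$. Polar coordinates in $\sigma^\perp$ give
\[
\int_{|\xi|\le2\tau}m^{-3}d\xi\lesssim N\iint_{\R^2}\big(M^{1/2}+|s|+M^{-1/2}|r|\big)^{-3}ds\,dr\lesssim N.
\]
Hence $[g^\flat\Theta m^{-1}]_3\lesssim\|g^\flat\|_3$ by \eqref{eq_KSS}. By \eqref{eq_cheb}, $g\Theta m^{-1}$ is the sum of an operator of norm at most $2\eps$ and one of rank at most $C\eps^{-3}\|g^\flat\|_3^3N$. Also $\|g^\flat\|_3\to0$ as $M\to\infty$.

Choosing first $\eps$ small, then $M$ large, and then $\tau$ large, we obtain $K=K'+K''$ with $\|K'\|\le1/2$ and $\operatorname{rank}K''\le\eta N$. Put $S=(I+K')^{-1}\chi_3e^{-Mt^2/2}$. Then $\mathcal G=\chi_3e^{Mt^2/2}GS$ and $Y_0=\ker(K''S)$ have the required properties.
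\end{proof}

Let $S_\sigma=\{\theta\in\mathbb S^{n-1}:\theta\perp\sigma\}$ and $\cH=L^2(S_\sigma)$. For $\theta\in S_\sigma$ we write $\zeta=\sigma+i\theta$. An \emph{amplitude} is a smooth function $a(x,\sigma,\theta)$, $\theta\in S_\sigma$, which vanishes for $x\notin B_5$. It defines an operator $E_a:\cH\to X$ by
\[
E_af(x)=N^{1/2}\int_{S_\sigma}e^{i\tau\theta\cdot x}a(x,\sigma,\theta)f(\theta)\,d\theta.
\]
The corank of an orthogonal projection is the dimension of its kernel.

\begin{prop}\label{prop_CGO}
Let $L$ be as in \eqref{eq_VW} and let $0<\eta<1$. Let $a$ be an amplitude and let $C_0,\gamma>0$ be such that, for all $\sigma,\theta$,
\begin{equation}\label{eq_amp}
\|a\|_2+\|\zeta\cdot\nabla a\|_2\le C_0,\qquad\|(-2\zeta\cdot\nabla+\zeta\cdot Z)a\|_{L^2(B_4)}\le\gamma.
\end{equation}
Then for all large $\tau$ and all $\sigma$, there are an orthogonal projection $P$ on $\cH$ of corank at most $3\eta N$ and an operator $U:\cH\to X$ such that $L_\tau U=0$ in $B_3$ and
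\[
\tn{E_aP}\le C_\eta C_0,\qquad\tn{U-E_aP}\le C_\eta\gamma.
\]
The constant $C_\eta$ depends only on $\eta$ and $L$.
\end{prop}

\begin{proof}
We have $\delta(\tau\theta+k)\lesssim|\zeta\cdot k|+|k|^2/\tau$. Therefore, for large $\tau$,
\[
[\varrho E_a]_2^2=\int_{S_\sigma}\|e^{i\tau\theta\cdot x}a\|_X^2\,d\theta\lesssim C_0^2.
\]
Next,
\[
L_\tau(e^{i\tau\theta\cdot x}a)=e^{i\tau\theta\cdot x}\big[\tau(-2\zeta\cdot\nabla+\zeta\cdot Z)a-\Delta a+V\cdot\nabla a+\nabla\cdot(Wa)\big].
\]
After multiplication by $\chi_3$, the first term has norm at most $\gamma$ in $Y$, and the next two have norm $\mathcal O(\tau^{-1})$. The last has norm $\lesssim\|Wa\|_2$ in general, and $\mathcal O(\tau^{-1})$ if $W$ is smooth. By density it tends to zero, uniformly in $\sigma,\theta$.

Thus $R=-\mathcal G\chi_3L_\tau E_a$ satisfies $[\varrho R]_2\lesssim C_\eta\gamma$ for large $\tau$. We have $L_\tau(E_a+R)f=0$ in $B_3$ whenever $\chi_3L_\tau E_af\in Y_0$, which holds on a closed subspace of codimension at most $\eta N$. By \eqref{eq_cheb}, each of $\varrho E_a$ and $\varrho R$ has norm at most $\eta^{-1/2}[\,\cdot\,]_2$ on such a subspace. Let $P$ project onto the intersection of the three subspaces, and put $U=(E_a+R)P$.
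\end{proof}

Applied to $L^*$ and $-\sigma$, the proposition gives solutions of $(L_\tau)^*U=0$ in $B_3$, with the same spaces $\cH$ and $X$. In that case \eqref{eq_amp} is replaced by the same conditions for $\bar a$, with $Z$ replaced by $-Z$.

\section{An averaged estimate for products of solutions}\label{sec_key}

Let $\tau_*\ge2^{10}$ be a power of $2$. We write $\E$ for the mean over $(\tau,\sigma)\in[\tau_*,2\tau_*]\times\mathbb S^{n-1}$. If $U$ takes values in $H^1$, then $U^*$ acts on $H^{-1}$ through the $L^2$ duality.

\begin{prop}\label{prop_key}
Let $L_1,L_2$ be as in \eqref{eq_VW}. Let $F\in\cL$ be such that $Q=\nabla\cdot F$ is supported in $B_2$. There is a measurable function $\cE_F(\tau,\sigma)$ such that
\[
[U_2^*QU_1]_1\le\cE_F\,\tn{U_1}\,\tn{U_2}
\]
for all $U_1,U_2:\cH\to X$ satisfying $L_{1,\tau}U_1=0$ and $(L_{2,\tau})^*U_2=0$ in $B_3$, and
\[
\E\,\cE_F\le C\|F\|_\cL.
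\]
The constant $C$ is independent of $\tau_*$ and $F$.
\end{prop}

In this section $\mu,\nu,\lambda,\kappa$ range over $1,2,4,\dots$, and $\nu_*=\tau_*/8$. We start with a version of the averaging estimate of \cite{HT}.

\begin{lem}\label{lem_avg}
For $\mu,\nu\le\nu_*$ and $f\in H^{-1}(\R^n)$,
\[
\big(\E[\Pi_\mu f\Pi_\nu]_2^2\big)^{1/2}\lesssim\mu\nu\,\big\|(\max(\mu,\nu)+|D|)^{-1}f\big\|_2.
\]
\end{lem}

\begin{proof}
Taking adjoints, we may assume $\mu\le\nu$. By Plancherel's theorem,
\[
[\Pi_\mu f\Pi_\nu]_2^2\lesssim N^{-1}\int|\hat f(-k)|^2\,\big|\{\xi:\delta(\xi)\le2\mu,\ \delta(\xi+k)\le2\nu\}\big|\,dk.
\]
For $\xi$ in this set, the nearest point $\tau\theta\in\Sigma$ satisfies $\delta(\tau\theta+k)\le4\nu$. The volume of the set is thus at most $C\mu^2N$ times the measure of these $\theta\in S_\sigma$. It suffices to show that, for $|k|\ge8\nu$ and uniformly random $\tau,\sigma,\theta$, the event $\delta(\tau\theta+k)\le4\nu$ has probability $\lesssim\nu^2/|k|^2$.

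The event requires
\[
|\sigma\cdot k|\le4\nu,\qquad\big|2\tau\theta\cdot k+|k|^2\big|\lesssim\nu\tau_*.
\]
The first condition has probability $\lesssim\nu/|k|$. Fix $\sigma$ satisfying it. The projection of $k$ onto $\sigma^\perp$ then has length at least $|k|/2$, so the second condition confines $\tau\theta$ to a slab in $\sigma^\perp$ of width $\lesssim\nu\tau_*/|k|$. The vector $\tau\theta$ is distributed in a ball of radius $2\tau_*$ in $\sigma^\perp$, with density $\lesssim\tau_*^{1-n}$. The conditional probability is therefore $\lesssim\nu/|k|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_key}]
Assume that $\tn{U_j}=1$. Each term below is bounded by an explicit measurable quantity that does not involve $U_1,U_2$, and $\cE_F$ is the sum of these quantities.

Put $\tilde U_j=\chi_2U_j$. Then $U_2^*QU_1=\tilde U_2^*Q\tilde U_1$ and $\tn{\tilde U_j}\lesssim1$. Fix $\beta\in C^\infty(\R;[0,1])$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
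\[
\pi_{\le\nu}=\beta(\delta/\nu),\qquad\pi_1=\pi_{\le1},\qquad\pi_\nu=\pi_{\le\nu}-\pi_{\le\nu/2}\ \ (\nu\ge2),\qquad\pi_h=1-\pi_{\le\nu_*}.
\]

\emph{Step 1. Frequencies far from $\Sigma$.} On the support of $\pi_h$ we have $\varrho\asymp J$. Let $\tn U,\tn{\tilde U}\lesssim1$. From $Qu=\nabla\cdot(Fu)-F\cdot\nabla u$ and \eqref{eq_fU} we get
\begin{align*}
[\tilde U^*Q\pi_hU]_1\le{}&[\bar F\tilde U]_2[\nabla\pi_hU]_2+[\bar F\cdot\tau^{-1}\nabla\Theta\tilde U]_2[\tau\pi_hU]_2\\
&+[\nabla(1-\Theta)\tilde U]_2[F\pi_hU]_2\lesssim\|F\|_\cL.
\end{align*}
Using this estimate and its adjoint, we are left with the sum over $\mu,\nu\le\nu_*$ of
\[
I_{\mu\nu}=(\pi_\mu\tilde U_2)^*Q\,\pi_\nu\tilde U_1.
\]
We treat $\mu\le\nu$. The terms with $\mu>\nu$ are handled by taking adjoints, since $U_2$ solves an equation of the same type as $U_1$.

Note that $[\pi_\mu\tilde U_j]_r\lesssim\mu^{-1}$ for $2\le r\le\infty$. If $\nu\le16$, then $[I_{\mu\nu}]_1\lesssim[\Pi_\mu Q\Pi_\nu]_2$, which has mean $\lesssim\|F\|_2$ by Lemma \ref{lem_avg}. From now on $\nu\ge32$.

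\emph{Step 2. Use of the equation.} Let $V,W$ be the coefficients of $L_1$. Then
\[
p(D)\tilde U_1=-(\chi_2V+\nabla\chi_2)\cdot\nabla_\tau U_1-\nabla_\tau\cdot\big((\chi_2W+\nabla\chi_2)U_1\big)+(\nabla\chi_2\cdot W)U_1.
\]
Multiplying by $\pi_\nu/p$, we write $\pi_\nu\tilde U_1$ as a sum of $2n+1$ terms $m_\nu gU'$ with the following properties:
\begin{itemize}
\item $g\in\cL$ is a fixed function, independent of $\nu,\tau,\sigma$;
\item $U'$ is $U_1$ or a component of $\tau^{-1}\nabla_\tau U_1$, so that $[\min(\varrho,\tau)U']_r\lesssim1$ for $2\le r\le\infty$;
\item $m_\nu(\xi)$ is supported in $\{\nu/2\le\delta\le2\nu\}$, and $|\p^\alpha m_\nu|\lesssim\nu^{-1-|\alpha|}$ for each multi-index $\alpha$.
\end{itemize}
The last bound holds because $|p|\asymp\tau\nu$, $|\nabla p|\lesssim\tau$ and $|\nabla^2p|\lesssim1$ on this set. We fix one of these terms.

First consider the part $(1-\pi_{\le\nu/16})U'$ of $U'$. Apply the second estimate in \eqref{eq_S3} where $|\xi|\le2\tau$, and the adjoint of the first where $|\xi|>2\tau$. This gives
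\[
[\Pi_\nu g(1-\pi_{\le\nu/16})U']_3\lesssim\nu^{-1/3}+\nu^{2/3}\tau^{-1}\lesssim\nu^{-1/3}.
\]
By H\"older's inequality with exponents $6,2,3$, this part contributes at most
\[
C(\mu\nu)^{-1}[\Pi_\mu Q\Pi_\nu]_2\,\nu^{-1/3}
\]
to $[I_{\mu\nu}]_1$. The mean of this quantity is $\lesssim\nu^{-1/3}\|F\|_2$, which is summable over $\mu\le\nu$.

There remain the parts $\pi_\lambda U'$ with $\lambda\le\nu/16$. Write $f_{\le\kappa}=\beta(|D|/\kappa)f$ and $f_{>\kappa}=f-f_{\le\kappa}$. Let $g=\sum_\kappa g_\kappa$ be the corresponding Littlewood--Paley decomposition. Since $\delta$ is $1$-Lipschitz, $m_\nu g_\kappa\Pi_\lambda=0$ unless $\kappa=2^l\nu$ with $l\ge-2$. We must therefore sum the operators
\[
(\mu\pi_\mu\tilde U_2)^*\,(K^{\le}+K^>)\,(\lambda\pi_\lambda U')
\]
over $\mu,\lambda,\nu,l$, where
\[
K^{\le}=\frac1{\mu\lambda}\Pi_\mu Q_{\le8\kappa}m_\nu g_\kappa\Pi_\lambda,\qquad K^{>}=\frac1{\mu\lambda}\Pi_\mu Q_{>8\kappa}m_\nu g_\kappa\Pi_\lambda.
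\]
The two outer factors are bounded in every norm $[\,\cdot\,]_r$, $r\ge2$. Thus, for any operator $K$,
\begin{equation}\label{eq_min}
[(\mu\pi_\mu\tilde U_2)^*K(\lambda\pi_\lambda U')]_1\lesssim\min\big([K]_1,[K]_{3/2},[K]_2\big).
\end{equation}
We also have $m_\nu=\Pi_\nu m_\nu\Pi_\nu$ and $\|m_\nu\|\lesssim\nu^{-1}$. The Cauchy--Schwarz inequality and two applications of Lemma \ref{lem_avg} give
\begin{equation}\label{eq_K1}
\begin{aligned}
\E[K^\le]_1&\lesssim2^{-l}\|(\nu+|D|)^{-1}Q_{\le8\kappa}\|_2\|g_\kappa\|_2,\\
\E[K^>]_1&\lesssim2^{-l}\|F\|_2.
\end{aligned}
\end{equation}

\emph{Step 3. The terms $K^\le$.} Fix $\mu,\lambda,l$, and let $\mathcal K$ be the sum of $K^\le$ over the admissible values of $\nu$. By Plancherel's theorem,
\[
\sum_\nu\|(\nu+|D|)^{-1}Q_{\le8\kappa}\|_2^2\lesssim\int|\hat F(k)|^2\sum_{2^{l+4}\nu\ge|k|}\frac{|k|^2}{(\nu+|k|)^2}\,dk\lesssim(l+3)\|F\|_2^2.
\]
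Since $\sum_\kappa\|g_\kappa\|_2^2\lesssim1$, it follows from \eqref{eq_K1} that
\begin{equation}\label{eq_Ka}
\E[\mathcal K]_1\lesssim(l+3)^{1/2}2^{-l}\|F\|_2.
\end{equation}

To gain decay in $\mu$ and $\lambda$, we factor
\[
\mathcal K=(\mu\lambda)^{-1}T_1^*\,\operatorname{diag}(\kappa m_\nu)_\nu\,T_2,
\]
where $T_1,T_2:L^2\to\ell^2(L^2)$ are given by
\[
T_1u=\big(\kappa^{-1}\overline{Q_{\le8\kappa}}\,\Pi_\mu u\big)_\nu,\qquad T_2u=(g_\kappa\Pi_\lambda u)_\nu.
\]
The diagonal factor has norm $\lesssim2^l$. We use the Littlewood--Paley inequality \cite[Theorem 6.1.2]{Gr}: if $\Psi\in C_0^\infty(\R^n)$ and $\Psi(0)=0$, then
\[
\Big\|\Big(\sum_\kappa|\Psi(D/\kappa)f|^2\Big)^{1/2}\Big\|_3\lesssim\|f\|_3.
\]
Since $T_2^*T_2=\Pi_\lambda(\sum|g_\kappa|^2)\Pi_\lambda$, this and \eqref{eq_S3} give $[T_2]_3\lesssim\lambda^{2/3}$. Similarly, $\kappa^{-1}Q_{\le8\kappa}=\Psi(D/\kappa)\cdot F$ with $\Psi(k)=ik\beta(|k|/8)$, so $[T_1]_3\lesssim\mu^{2/3}\|F\|_3$. Hence
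\begin{equation}\label{eq_Kb}
[\mathcal K]_{3/2}\lesssim2^l(\mu\lambda)^{-1/3}\|F\|_3.
\end{equation}
Taking the geometric mean of \eqref{eq_Ka} and \eqref{eq_Kb} with weights $2/3$ and $1/3$, we get
\[
\E\min\big([\mathcal K]_1,[\mathcal K]_{3/2}\big)\lesssim(l+3)^{1/3}2^{-l/3}(\mu\lambda)^{-1/9}\|F\|_\cL.
\]
This is summable over $\mu,\lambda,l$, and \eqref{eq_min} applies.

\emph{Step 4. The terms $K^>$.} Here we move $m_\nu$ to the right of $g_\kappa$. Let $g_\kappa^y=g_\kappa(\cdot-y)$. As $\hat g_\kappa$ is supported in $\{|k|\le2\kappa\}$, we have
\[
m_\nu(D)g_\kappa=\int g_\kappa^y\,b_y(D)\,dy,\qquad b_y(\xi)=\frac1{(2\pi)^n}\int e^{iy\cdot k}m_\nu(\xi+k)\beta\Big(\frac{|k|}{2\kappa}\Big)dk.
\]
Integration by parts, using $\kappa\ge\nu/4$, shows that
\[
\sup_\xi|b_y(\xi)|\lesssim\nu^{-1}\kappa^n(1+\nu|y|)^{-n-1}.
\]
Consequently,
\[
[K^>]_2\lesssim\frac{\kappa^n}{\mu\lambda\nu}\int(1+\nu|y|)^{-n-1}[\Pi_\mu f_y\Pi_\lambda]_2\,dy,\qquad f_y=Q_{>8\kappa}\,g_\kappa^y.
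\]
The distribution $f_y$ does not depend on $\tau,\sigma$, so Lemma \ref{lem_avg} applies to it. We have
\[
f_y=\nabla\cdot(F_{>8\kappa}g_\kappa^y)-F_{>8\kappa}\cdot\nabla g_\kappa^y,
\]
and both terms have frequencies of size at least $6\kappa$. By Bernstein's inequalities,
\[
\|(1+|D|)^{-1}f_y\|_2\lesssim\|F\|_3\|g_\kappa\|_6\lesssim\|F\|_3\|g\|_3^{1/2}(\kappa\|g\|_n)^{1/2}\lesssim\kappa^{1/2}\|F\|_3.
\]
It follows that $\E[K^>]_2\lesssim\nu^{-1/2}2^{(n+1/2)l}\|F\|_3$. We take the geometric mean of this bound, with weight $1/(n+2)$, and the second bound in \eqref{eq_K1}. This gives
\[
\E\min\big([K^>]_1,[K^>]_2\big)\lesssim(2^l\nu)^{-1/(2n+4)}\|F\|_\cL.
\]
There are $\mathcal O(\log^2\nu)$ pairs $\mu,\lambda\le\nu$, so the sum over $\mu,\lambda,\nu,l$ converges. In view of \eqref{eq_min}, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm_main} and Corollaries \ref{cor_real}--\ref{cor_mag}}\label{sec_proof}

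Let $L_j=L_{A_j,q_j}$ and $Z_j=-2iA_j$. Put $Z=Z_1-Z_2$ and $Q=q_1-q_2=\nabla\cdot F$, with $F\in\cL$. The equality of the Cauchy data will be used only through the following property.

\medskip
$(*)$ \emph{For every solution $u_1\in H^1_{\rm loc}(B_3)$ of $L_1u_1=0$, there is a solution $\tilde u\in H^1_{\rm loc}(B_3)$ of $L_2\tilde u=0$ with $\tilde u=u_1$ outside $B_1$.}
\medskip

To obtain $\tilde u$, replace $u_1$ inside $\Omega$ by a solution for $L_2$ with the same Cauchy data. The equality of the traces gives $\tilde u\in H^1_{\rm loc}$, and the equality of the forms \eqref{eq_form} gives $L_2\tilde u=0$ in $B_3$.

Under $(*)$, we have $(L_1-L_2)u_1=L_2(\tilde u-u_1)$, and $\tilde u-u_1$ has compact support. So $(L_1-L_2)u_1$ is orthogonal to every $H^1_{\rm loc}$ solution of $L_2^*u_2=0$ in $B_3$. Consequently,
\begin{equation}\label{eq_id}
U_2^*(Z\cdot\nabla_\tau+Q)U_1=0
\end{equation}
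whenever $L_{1,\tau}U_1=0$ and $(L_{2,\tau})^*U_2=0$ in $B_3$.

We shall test \eqref{eq_id} on the space of planes
\[
\cP=\{(\sigma,\theta,y):\sigma\in\mathbb S^{n-1},\ \theta\in S_\sigma,\ y\perp\sigma,\theta\}.
\]
It carries the measure $dy\,d\theta\,d\sigma$, with $d\sigma$ normalized. Let
\[
\cR f(\sigma,\theta,y)=\int_{\R^2}f(y+s_1\sigma+s_2\theta)\,ds.
\]
The Fourier transform of $\cR f$ in $y$ is the restriction of $\hat f$ to $\{\sigma,\theta\}^\perp$. Hence, by rotation invariance,
\begin{equation}\label{eq_Radon}
\|\cR f\|_{L^2(\cP)}^2=c_n\int|\hat f(k)|^2|k|^{-2}dk.
\end{equation}
Thus $\cR$ extends by continuity to $Z$ and $Q$.

The next lemma adapts the trace argument of \cite{CJLT1} to variable amplitudes.

\begin{lem}\label{lem_trace}
Let $a_1,a_2$ be amplitudes, let $f_0\in C_0^\infty(\R^n)$ and $f\in C_0^\infty(\R^n;\C^n)$, and put
\[
T=E_{a_2}^*(f_0+\tau^{-1}f\cdot\nabla_\tau)E_{a_1},\qquad \mathfrak s=\cR\big((f_0+\zeta\cdot f)a_1\bar a_2\big).
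\]
Let $\cE(\tau,\sigma)$ be measurable. Suppose that for all large $\tau$ and all $\sigma$ there are orthogonal projections $P_1,P_2$ of corank at most $3\eta N$ with $[P_2TP_1]_1\le\cE$. Then, with $C$ depending only on $n$,
\[
\Big|\int_\cP\mathfrak s\Big|\le C\eta^{1/2}\|\mathfrak s\|_{L^2(\cP)}+\limsup_{\tau_*\to\infty}\E\,\cE.
\]
\end{lem}

\begin{proof}
The operator $T$ is a product of two Hilbert--Schmidt operators. Its kernel is $N\hat\Gamma(\tau(\theta'-\theta),\theta',\theta)$, where $\hat\Gamma(k,\theta',\theta)=\int e^{-ik\cdot x}\Gamma(x,\theta',\theta)\,dx$ and
\[
\Gamma(x,\theta',\theta)=\overline{a_2(x,\sigma,\theta')}\,\big(f_0+\zeta\cdot f+\tau^{-1}f\cdot\nabla\big)a_1(x,\sigma,\theta).
\]
Hence $N^{-1}\tr T\to\iint\mathfrak s\,dy\,d\theta$ as $\tau\to\infty$. Moreover,
\[
[T]_2^2=N\iint|\hat\Gamma(\tau(\theta'-\theta),\theta',\theta)|^2d\theta'd\theta\to(2\pi)^{n-2}\iint|\mathfrak s|^2dy\,d\theta.
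\]
To see this, substitute $k=\tau(\theta'-\theta)$. The dilated sphere converges to its tangent space $\{\sigma,\theta\}^\perp$, and $\hat\Gamma$ decays rapidly in $k$, uniformly in the other variables. Both limits are uniform in $\sigma$. Finally, $T=P_2TP_1+(I-P_2)T+P_2T(I-P_1)$ gives
\[
N^{-1}|\tr T|\le\cE+2(3\eta)^{1/2}[T]_2.
\]
Take the mean and let $\tau_*\to\infty$.
\end{proof}

\begin{prop}\label{prop_rec}
If $(*)$ holds, then $\curl A_1=\curl A_2$ in $\R^n$. If in addition $A_1=A_2$, then $q_1=q_2$.
\end{prop}

\begin{proof}
\emph{The amplitudes.} Fix $\psi\in C_0^\infty(\cP)$ with $|\psi|\le1$, and parameters $\ell\ge1$ and $\eta,\eps\in(0,1)$. Let $f^\eps$ denote the convolution of $f$ with a standard nonnegative mollifier supported in $B_\eps$. Put
\[
\gamma_\eps=\eps+\sum_j\|Z_j-Z_j^\eps\|_\cL,
\]
which tends to zero with $\eps$. The smooth functions
\[
\Phi_j(x,\sigma,\theta)=\frac1{4\pi}\int_{\R^2}\frac{\zeta\cdot Z_j^\eps(x-s_1\sigma-s_2\theta)}{s_1+is_2}\,ds
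\]
solve $2\zeta\cdot\nabla\Phi_j=\zeta\cdot Z_j^\eps$.

We regard functions on $\cP$ as functions of $(x,\sigma,\theta)$, taking $y$ to be the projection of $x$ onto $\{\sigma,\theta\}^\perp$. They are then annihilated by $\zeta\cdot\nabla$. Let
\[
h=\cR\big((|Z_1|^3+|Z_2|^3)^\eps\big),\qquad b=\beta(h/\ell).
\]
We have $|s|^{-1}\in L^{3/2}_{\rm loc}(\R^2)$, and $Z_j^\eps$ is supported in $B_2$. So the inequalities of H\"older and Jensen give $|\Phi_j|\le Ch^{1/3}$. Also $\int_\cP h\le C$, and therefore
\begin{equation}\label{eq_bad}
|\{b\ne1\}|\le C/\ell.
\end{equation}
Define
\[
a_1=\chi_4\,\psi\,b\,e^{\Phi_1},\qquad\bar a_2=\chi_4\,b\,e^{-\Phi_2},\qquad E_j=E_{a_j}.
\]
Then $|a_j|\le C_\ell$ uniformly in $\eps$. Thus $a_1$ satisfies \eqref{eq_amp} for $L_1$, with $C_0=C_\ell$ and $\gamma=C_\ell\gamma_\eps$, and $a_2$ satisfies the corresponding conditions for $L_2^*$. For large $\tau$, Proposition \ref{prop_CGO} provides $P_j$ and $U_j$ for which \eqref{eq_id} holds and
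\begin{equation}\label{eq_UE}
\tn{E_jP_j}+\tn{U_j}\le C_{\eta,\ell},\qquad\tn{U_j-E_jP_j}\le C_{\eta,\ell}\gamma_\eps.
\end{equation}
The constants do not depend on $\eps$.

\emph{Recovery of the curl.} Take $T=E_2^*\tau^{-1}Z^\eps\cdot\nabla_\tau E_1$. By \eqref{eq_fU} and $J\lesssim\tau\varrho$,
\[
[\tilde U^*\tau^{-1}f\cdot\nabla_\tau U]_1\lesssim\|f\|_\cL\tn U\,\tn{\tilde U}
\]
for all $f,U,\tilde U$. By \eqref{eq_UE}, we may therefore replace $E_jP_j$ by $U_j$ and $Z^\eps$ by $Z$ in $P_2TP_1$, at a cost of $C_{\eta,\ell}\gamma_\eps$. Then \eqref{eq_id} and Proposition \ref{prop_key} give
\[
[P_2TP_1]_1\le C_{\eta,\ell}(\gamma_\eps+\tau^{-1}\cE_F).
\]

The function $\mathfrak s$ of Lemma \ref{lem_trace} is $\psi b^2\cR(\zeta\cdot Z^\eps e^\Phi)$, where $\Phi=\Phi_1-\Phi_2$. As in \cite{ER}, the factor $e^\Phi$ can be dropped. Indeed,
\[
\zeta\cdot Z^\eps(e^\Phi-1)=2\zeta\cdot\nabla(e^\Phi-1-\Phi),
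\]
and $e^\Phi-1-\Phi=\mathcal O(|s|^{-2})$ at infinity on each plane. The integral over the plane thus vanishes by the divergence theorem.

Applying Lemma \ref{lem_trace}, and removing $b^2$ by means of \eqref{eq_bad}, we obtain
\[
\Big|\int_\cP\psi\,\zeta\cdot\cR Z^\eps\Big|\le C(\eta^{1/2}+\ell^{-1/2})\|\cR Z^\eps\|_{L^2(\cP)}+C_{\eta,\ell}\gamma_\eps.
\]
By \eqref{eq_Radon}, $\cR Z^\eps\to\cR Z$ in $L^2(\cP)$. Let $\eps\to0$, and then $\eta\to0$ and $\ell\to\infty$. Since $\psi$ is arbitrary, $\zeta\cdot\cR Z=0$.

As $\hat Z$ is continuous, $(\sigma+i\theta)\cdot\hat Z(k)=0$ whenever $\sigma,\theta,k$ are mutually orthogonal. Using both $\theta$ and $-\theta$, and $n\ge3$, we find that $\sigma\cdot\hat Z(k)=0$ for all $\sigma\perp k$. Hence $\curl Z=0$.

\emph{Recovery of the potential.} Suppose now that $A_1=A_2$, so that $Z=0$ and $\Phi_1=\Phi_2$. Let $\eps'\in(0,1)$ and take $T=E_2^*Q^{\eps'}E_1$. Then $\mathfrak s=\psi b^2\cR Q^{\eps'}$. By \eqref{eq_id},
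\[
U_2^*Q^{\eps'}U_1=-U_2^*(Q-Q^{\eps'})U_1.
\]
So \eqref{eq_UE} and Proposition \ref{prop_key} give
\[
[P_2TP_1]_1\le C_{\eta,\ell}\big(\|Q^{\eps'}\|_\infty\gamma_\eps+\cE_{F-F^{\eps'}}\big).
\]
From Lemma \ref{lem_trace}, \eqref{eq_Radon} and \eqref{eq_bad}, we get
\[
\Big|\int_\cP\psi\,\cR Q^{\eps'}\Big|\le C(\eta^{1/2}+\ell^{-1/2})\|F\|_2+C_{\eta,\ell}\big(\|Q^{\eps'}\|_\infty\gamma_\eps+\|F-F^{\eps'}\|_\cL\big).
\]
Let $\eps\to0$, then $\eps'\to0$, and finally $\eta\to0$ and $\ell\to\infty$. It follows that $\cR Q=0$, and $Q=0$ by \eqref{eq_Radon}.
\end{proof}

The gauge function may be unbounded, so its action on solutions needs justification.

\begin{lem}\label{lem_gauge}
Let $\varphi\in W^{1,n}(\R^n;\C)$ have compact support, and let $(\tilde A,\tilde q)$ be the right hand sides in \eqref{eq_gauge}. If $u\in H^1_{\rm loc}(B_3)$ solves $L_2u=0$, then $w=e^{-i\varphi}u$ belongs to $H^1_{\rm loc}(B_3)$ and solves $L_{\tilde A,\tilde q}w=0$.
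\end{lem}

\begin{proof}
If $\varphi$ is bounded, then $e^{\pm i\varphi}$ preserves $H^1_{\rm loc}$, and the claim follows by computing the form. In general, let $\varphi_k$ be obtained by truncating the real and imaginary parts of $\varphi$ at $\pm k$, and put $w_k=e^{-i\varphi_k}u$.

In the weak equation for $w_k$, the first order coefficients are bounded by $g$ and the zeroth order coefficient by $g^2$, where $g\in L^n$ is independent of $k$. For each $\eps>0$ we have $\|gf\|_2\le\eps\|\nabla f\|_2+C_\eps\|f\|_2$. Testing with $\chi^2\bar w_k$, $\chi\in C_0^\infty(B_3;\R)$, therefore gives
\[
\|\chi\nabla w_k\|_2\le C\|w_k\|_{L^2(\operatorname{supp}\chi)},
\]
with $C$ independent of $k$.

By Trudinger's inequality \cite[Theorem 7.15]{GT}, $e^{|\varphi|}\in L^r_{\rm loc}$ for every $r<\infty$. Since $u\in L^{2n/(n-2)}_{\rm loc}$, we get $|w_k|\le e^{|\varphi|}|u|\in L^2_{\rm loc}$. Thus $w_k\to w$ weakly in $H^1_{\rm loc}$. As $\nabla\varphi_k\to\nabla\varphi$ in $L^n$, we can pass to the limit in the equation.
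\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Proposition \ref{prop_rec}, the field $A_1-A_2$ is curl free in $\R^n$. Hence $A_1-A_2=\nabla\varphi$ for some $\varphi\in W^{1,n}(\R^n)$ vanishing outside $B_1$. In the notation of Lemma \ref{lem_gauge}, $\tilde A=A_1$ and $\tilde q\in\Wq$. By that lemma, the pair $L_1$, $L_{A_1,\tilde q}$ satisfies $(*)$. A second application of Proposition \ref{prop_rec} gives $q_1=\tilde q$.
\end{proof}

The second identity in \eqref{eq_gauge} can be written as
\begin{equation}\label{eq_inv}
q_1+i\nabla\cdot A_1-A_1^2=q_2+i\nabla\cdot A_2-A_2^2\quad\text{in }\R^n.
\end{equation}
Applied to the potentials $q_j'=q_j-i\nabla\cdot A_j+A_j^2$, this proves Corollary \ref{cor_mag}. If the coefficients are real, then $\varphi$ is real, and the imaginary part of \eqref{eq_inv} gives $\Delta\varphi=0$ in $\R^n$. Hence $\varphi=0$, which proves Corollary \ref{cor_real}.

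For the remaining corollaries we need a weak maximum principle. Its proof is that of \cite[Theorem 8.1]{GT}.

\begin{lem}\label{lem_max}
Let $V\in L^n(\R^n;\R^n)$. If $f\in H^1(\R^n;\R)$ has compact support and $-\Delta f+V\cdot\nabla f=0$ in $\R^n$, then $f=0$.
\end{lem}

\begin{proof}
Suppose that $m=\operatorname{ess\,sup}f\in(0,\infty]$. For $0<t<m$, put $f_t=(f-t)_+$ and $\Omega_t=\{f>t,\ \nabla f\ne0\}$. Testing with $f_t$ gives
\[
0<\|\nabla f_t\|_2^2\le C\|V\|_{L^n(\Omega_t)}\|\nabla f_t\|_2^2.
\]
Since $\nabla f=0$ almost everywhere on $\{f=m\}$, we have $|\Omega_t|\to0$ as $t\to m$. This is a contradiction. The same argument applies to $-f$.
\end{proof}

In Corollary \ref{cor_adv} we have $A_j=iV_j/2$ and $q_j=0$. Theorem \ref{thm_main} gives $V_1-V_2=\nabla f$ with $f$ real and compactly supported. Then \eqref{eq_inv} reads $-\Delta f+\frac12(V_1+V_2)\cdot\nabla f=0$, and so $f=0$.

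\section{Proof of Corollary \ref{cor_fluid}}\label{sec_fluid}

Case (i) follows from Corollary \ref{cor_real}. For the other cases we separate the powers of $\omega$, as in \cite{AN} and \cite{Liu}. No boundary determination is needed, because \eqref{eq_gauge} holds in all of $\R^n$.

Put $w_j=v_j/c_j^2$ and $r_j=\frac12\nabla\log\rho_j$ in $\Omega$. Extend these fields, and the functions $c_j^{-2}$ and $\alpha_j/c_j$, by zero. Then $A_j=\omega w_j+ir_j$. By Theorem \ref{thm_main}, there are real compactly supported $f,g\in W^{1,n}(\R^n)$ with
\[
w_1-w_2=\nabla f,\qquad r_1-r_2=\nabla g.
\]
By \eqref{eq_inv}, at each measured frequency the two expressions
\[
-\omega^2(c_j^{-2}+|w_j|^2)-\nabla\cdot r_j+|r_j|^2,\qquad\nabla\cdot w_j-2r_j\cdot w_j-2\alpha_j/c_j
\]
do not depend on $j$. Using the first one at two frequencies, we get
\begin{equation}\label{eq_two}
c_1^{-2}+|w_1|^2=c_2^{-2}+|w_2|^2,\qquad-\Delta g+(r_1+r_2)\cdot\nabla g=0.
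\end{equation}
Lemma \ref{lem_max} gives $g=0$. So $r_1=r_2$, and $\rho_1/\rho_2$ is locally constant. The second expression now yields
\[
H:=\Delta f-2r_1\cdot\nabla f=2\omega^{z_1}\frac{\alpha_{0,1}}{c_1}-2\omega^{z_2}\frac{\alpha_{0,2}}{c_2}.
\]
In particular, $H$ is a function, it is independent of $\omega$, and it vanishes outside $\Omega$.

In case (ii), $H=0$. In case (iii), for almost every $x\in\Omega$ the last equality holds at three values of $\omega$. By Rolle's theorem, a nontrivial linear combination of at most three distinct real powers of $\omega$ has at most two positive zeros. So the equality holds at $x$ for all $\omega>0$. As $z_j(x)\ne0$, this forces $H(x)=0$ and $\alpha_1/c_1=\alpha_2/c_2$ at $x$.

In both cases Lemma \ref{lem_max} gives $f=0$, that is, $w_1=w_2$. Then $c_1=c_2$ by \eqref{eq_two}, and hence $v_1=v_2$ and $\alpha_1=\alpha_2$. \qed

\appendix
\section{Solvability with a convexified weight}\label{app}

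We use the notation of Section \ref{sec_CGO}. Let $t=\sigma\cdot x$, $\p_t=\sigma\cdot\nabla$, $\phi=\tau t+Mt^2/2$ and $\Delta_\phi=e^{-\phi}\Delta e^\phi$. The first part of the proof below is the standard convexification argument; see \cite{KSU}, \cite{ST}. The additional bound on $\p_tGf$, with no loss in $M$, is what makes the $L^3$ estimate in Proposition \ref{prop_solv} uniform.

\begin{lem}\label{lem_free}
Let $M\ge1$ and $\tau\ge10M^2$. There is a linear map $G:Y\to X$ such that $Gf$ is supported in $B_4$, $-\Delta_\phi Gf=f$ in $B_3$, and
\[
M^{1/2}\|Gf\|_2+\|\tau J^{-1}\p_tGf\|_2+M^{-1/2}\|Gf\|_X\le C\|f\|_Y,
\]
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Write $-\Delta_\phi^*=\mathsf A+\mathsf B$, where $\mathsf A=-\Delta-(\phi')^2$ is symmetric and $\mathsf B=2\phi'\p_t+M$ is antisymmetric. Their commutator is $-4M\p_t^2+4M(\phi')^2$, and $\tau/2\le\phi'\le2\tau$ on $B_5$. Thus, for $v\in C_0^\infty(B_5)$,
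\[
\|\Delta_\phi^*v\|_2^2\ge\|\mathsf Av\|_2^2+M\tau^2\|v\|_2^2.
\]
Also
\[
\|\nabla v\|_2^2=(\mathsf Av,v)+\|\phi'v\|_2^2\lesssim\tau^{-2}\|\mathsf Av\|_2^2+\tau^2\|v\|_2^2.
\]
Hence $M^{1/2}\|Jv\|_2\lesssim\|\Delta_\phi^*v\|_2$.

Let $\|f\|_Y\le1$. The Riesz theorem, applied in the closure of $\Delta_\phi^*C_0^\infty(B_5)$ in $L^2(B_5)$, gives a solution $u$ of $-\Delta_\phi u=f$ in $B_5$. It depends linearly on $f$, and $\|u\|_{L^2(B_5)}\lesssim M^{-1/2}$. Put $w=Gf=\chi_3u$. Then $\|w\|_2\lesssim M^{-1/2}$, and
\[
-\Delta_\phi w=\chi_3f-2(\nabla+\phi'\sigma)\cdot(u\nabla\chi_3)+u\Delta\chi_3
\]
has norm $\lesssim1$ in $Y$. Since
\[
-\Delta_\phi w=p(D)w-2M(\p_t+\tau)(tw)+Mw-M^2t^2w,
\]
we get $\|p(D)w\|_Y\lesssim M^{1/2}$. As $|p|\asymp J\delta$, it follows that $\|w\|_X\lesssim M^{1/2}$. In particular, $\|\p_tw\|_2\lesssim M^{1/2}$.

To improve the last bound, let $S=p(D)-2M\tau t$. Then
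\[
Sw=-\Delta_\phi w+2Mt\p_tw+Mw+M^2t^2w,
\]
so $\|Sw\|_Y\lesssim1+M^{3/2}/\tau\lesssim1$. Put $\tilde w=J^{-1}w$, and note that $\tilde w,t\tilde w\in H^2$. Since $\|[t,J^{-1}]\|\le\tau^{-2}$, we have $\|S\tilde w\|_2\lesssim1$.

The symmetric and antisymmetric parts of $S$ are $-\Delta-\tau^2-2M\tau t$ and $-2\tau\p_t$. Their commutator is $-4M\tau^2$. Therefore
\[
4\tau^2\|\p_t\tilde w\|_2^2\le\|S\tilde w\|_2^2+4M\tau^2\|\tilde w\|_2^2\lesssim1+M\|w\|_2^2\lesssim1,
\]
which is the remaining estimate.
\end{proof}

\end{document}
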